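\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathsf A}}
\newcommand{\M}{{\mathsf M}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Dimension-free approximate diagonalisation]{Positive angles and dimension-free approximate diagonalisation in finite von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every contraction in a finite von Neumann algebra lies within $\eps$, in operator norm, of an operator similar to a normal operator with finite spectrum. The condition number of the similarity depends only on $\eps$. The proof is based on Jensen's inequality for the Fuglede-Kadison determinant. As applications, quasinilpotent elements of a finite von Neumann algebra are norm limits of nilpotents, and continuous inner functions with values in such an algebra are uniform limits of finite Blaschke-Potapov products.
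\end{abstract}

\maketitle

\section{Introduction}

Two subspaces of a Hilbert space are at positive angle when the projection onto one along the other is bounded. The theorem of Helson and Szeg\"o \cite{HSz} decides when this happens for the past and the future of a stationary process. Labuschagne and Xu \cite{LX} carried that theorem over to Arveson's finite subdiagonal algebras \cite{ar}. Their main tools, the Fuglede-Kadison determinant and Jensen's inequality, make no reference to dimension. We use the same tools on a different angle problem, the one for the spectral subspaces of an arbitrary operator in a finite von Neumann algebra $\M$.

Haagerup and Schultz \cite{HS2} constructed such subspaces for every element of a ${\rm II}_1$ factor, and Dykema, Sukochev and Zanin \cite{DSZ} derived from them an analogue of Schur's triangular form. To pass from a triangular form to a diagonal one, the subspaces must be at uniformly positive angles. Dykema and Krishnaswamy-Usha \cite{DK} showed that this fails even for the circular operator. It is then natural to ask whether a perturbation of small norm can always repair the angles. In $B(H)$ it cannot, because of the Fredholm index; the closure of the algebraic operators there was determined by Voiculescu \cite{Vo}.

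For the matrix algebra $\mathbb M_n$ the problem is a quantitative one, raised by Davies \cite{Da}. Given a contraction $a\in\mathbb M_n$ and $\eps>0$, one looks for a normal $y$ and an invertible $v$ with
\begin{equation}\label{goal}
 \|a-vyv^{-1}\|\le\eps,\qquad \|v\|\,\|v^{-1}\|\le\kappa,
\end{equation}
and with $\kappa$ as small as possible. Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} settled Davies' conjecture by showing that $\kappa=4n^{3/2}(1+1/\eps)$ is admissible. Banks, Garza-Vargas, Kulkarni and Srivastava \cite{BGKS} showed that one can also move the pseudospectrum off a grid. Both papers use Gaussian perturbations, and their bounds grow polynomially with $n$.

Our first aim is a dimension-free estimate for a single angle. If $b$ has no spectrum on the unit circle $\T$, the underlying space splits into the vectors whose orbit decays in the future and those with an orbit decaying in the past. Theorem \ref{angle} shows that every $a\in\M$ is within $4\eps$ of such a $b$ for which the associated projection has norm at most $7/\eps$. The order $1/\eps$ is optimal.

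Our main aim is to control all the angles at once. Theorem \ref{main} asserts the following.

\medskip
\noindent\emph{For every $\eps>0$ there is $\kappa=\kappa(\eps)$ such that \eqref{goal} can be solved in $\M$, with $y$ having at most $\kappa$ spectral values, for every contraction $a$ in every finite von Neumann algebra $\M$.}
\medskip

\noindent In particular the dependence on $n$ can be removed from \eqref{goal}. As far as we know, neither this nor the mere density of the elements with finite spectrum in a ${\rm II}_1$ factor was known. In the last section we deduce the analogue for finite algebras of the Apostol-Voiculescu theorem on quasinilpotents \cite{AV}, and an approximation theorem for inner functions in the subdiagonal algebra $H^\infty(\T)\bar\otimes\M$.

The perturbation is found by nearly maximising
$$b\mapsto\int\log\Delta(z-b)\,d\mu(z)-\eps^{-2}\|b-a\|_2^2,$$
where $\Delta$ is the determinant and $\mu$ lives on the curves that the spectrum should avoid. Although the penalty is an $L^2$ norm, $b-a$ turns out to be small in operator norm. Using an extremal point to avoid many bad sets at once is in the spirit of Bang's solution of the plank problem \cite{Ba}, and cutting along a grid is suggested by \cite{BGKS}. The direct estimates only show that the error made in rounding the spectrum to the grid stays bounded as the mesh shrinks. To make it small we compare many scales, using the Hilbert space case of James' criterion for super-reflexivity \cite{Ja}.

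We do not determine the growth of $\kappa(\eps)$. The proof gives a triple exponential in $\eps^{-2}$, against a lower bound of order $1/\eps$. So the bound of \cite{BKMS} remains better when $n$ is fixed and $\eps$ is small. For the resolvent and the individual spectral projections of a matrix we do obtain the optimal order $1/\eps$, with an absolute constant (Proposition \ref{LRG}).

\section{Preliminaries}

Unless stated otherwise, $\M$ carries a faithful normal tracial state $\tau$, and $L^p(\M)$ are the associated $L^p$-spaces \cite{px}. The operator norm is written $\|\cdot\|$. For finite rank operators on a Hilbert space, $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to the usual trace $\Tr$, and $u\otimes v$ is the operator $\xi\mapsto\la\xi,v\ra u$. Normalised Haar measure on $\T^k$ is denoted by $dt$. The letter $C$ and the symbols $\lesssim$, $\gtrsim$, $O(\cdot)$ involve absolute constants only.

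For $x\in L^1(\M)$ put
$$\ell(x)=\log\Delta(x)=\tau(\log|x|)=\inf_{\rho>0}\tau\big(\log(|x|+\rho)\big)\in[-\infty,\|x\|_1].$$
We have $\ell(xy)=\ell(x)+\ell(y)$ for $y\in\M$; see \cite{FK,HS1}. Applied to block matrices, multiplicativity gives Sylvester's identity $\ell(1-xy)=\ell(1-yx)$ for rectangular matrices over $\M$, the traces being $\Tr\otimes\tau$. The map taking $x$ to its singular value function is contractive from $L^1(\M)$ to $L^1(0,1)$ \cite{DDP}. So each term of the above infimum is continuous, and $\ell$ is upper semicontinuous on $L^1(\M)$.

If $\A$ is a finite subdiagonal algebra with expectation $\Phi$, Jensen's inequality states that $\Delta(\Phi(h))\le\Delta(h)$ for $h\in H^1(\A)$ \cite[3.3]{BL}. For $\A=H^\infty(\T)\bar\otimes\M$ it gives
$$\ell(x)\le\int_\T\ell(x+ty)\,dt,\qquad x,y\in L^1(\M).$$
Thus $\ell$ is plurisubharmonic. We shall often use that the mean of a plurisubharmonic function over a torus centred at the origin increases with each radius.

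We need two elementary lemmas.

\begin{lemma}\label{mahler}
Let $X,Y$ be finite rank operators, with $Y$ of rank at most one. Then
$$|\Tr(XY)|\le2\exp\Big(2\int_{\T^2}\log|\det(1-t_1X-t_2Y)|\,dt\Big).$$
\end{lemma}

\begin{proof}
The determinant equals $p_0(t_1)+t_2p_1(t_1)$ for polynomials with $p_0(0)=1$. The mixed derivative of its logarithm at the origin is $(p_1/p_0)'(0)=-\Tr(XY)$. Let $h$ be the outer function with $|h|=\max(|p_0|,|p_1|)$ on $\T$. The integral in the statement is $\log|h(0)|$, and $f_i=p_i/h$ lies in the unit ball of $H^\infty(\T)$. Hence
$$|(p_1/p_0)'(0)|=|h(0)|^2\,|f_1'(0)f_0(0)-f_1(0)f_0'(0)|\le2|h(0)|^2.\qedhere$$
\end{proof}

The second is the excision of pure states \cite{AAP}.

\begin{lemma}\label{excision}
Let $\omega$ be a pure state of $\M$, let $F\subset\M$ be norm compact and let $\theta>0$. There is a nonzero projection $p\in\M$ with $\|pxp-\omega(x)p\|\le\theta$ for all $x\in F$.
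\end{lemma}

\begin{proof}
It suffices to treat finite $F$. By purity, $\ker\omega=L+L^*$, where $L=\{l:\omega(l^*l)=0\}$ \cite[3.13.6]{Pe}. Write $x-\omega(x)=l_x+m_x^*$ with $l_x,m_x\in L$, and put $h=\sum_x(l_x^*l_x+m_x^*m_x)$. Since $\omega(h)=0$, the spectral projection $p$ of $h$ for $[0,\theta^2/4]$ is nonzero. It satisfies $\|l_xp\|,\|m_xp\|\le\theta/2$.
\end{proof}

\section{A positive angle theorem}

In this section we fix $a\in\M$, $0<\eps\le1$, and a probability measure $\mu$ with compact support $\Gamma\subset\C$. We assume that for some $0<\gamma\le1$,
\begin{equation}\label{regular}
 \mu\{z:|z-\lambda|\le r\}\ge\gamma r,\qquad\lambda\in\Gamma,\ 0<r\le1.
\end{equation}
Put $\delta=\gamma/1000$. The next proposition constructs the perturbation. That it is close to $a$ will be seen afterwards.

\begin{proposition}\label{variation}
There is $b\in\M$ whose spectrum does not meet $\Gamma$ and whose resolvent $R(z)=(z-b)^{-1}$ satisfies
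\begin{gather}
 \|R(z)\|\le(\delta\eps^2)^{-1},\qquad z\in\Gamma,\label{res}\\
 \Big\|2\eps^{-2}(b-a)^*+\int R\,d\mu\Big\|\le\delta.\label{first}
\end{gather}
Moreover, for all $X_1,\dots,X_k\in\M$,
\begin{equation}\label{second}
 \int_\Gamma\int_{\T^k}\ell\Big(1-R(z)\sum_jt_jX_j\Big)\,dt\,d\mu(z)\le\sum_j\big(\eps^{-2}\|X_j\|_2^2+\delta\|X_j\|_1\big).
\end{equation}
\end{proposition}

\begin{proof}
Define $F:L^1(\M)\to(-\infty,\infty]$ by
$$F(y)=\eps^{-2}\|y-a\|_2^2-\int\ell(z-y)\,d\mu(z).$$
The $L^2$ norm is lower semicontinuous on $L^1(\M)$, so $F$ is lower semicontinuous by Fatou's lemma. It is finite at large scalars. It is bounded below because $\ell(z-y)\le|z|+\|a\|+\|y-a\|_2$. Ekeland's variational principle \cite{Ek} therefore gives $b$ with $F(b)<\infty$ and $F(b)\le F(b+X)+\delta\|X\|_1$ for all $X$. So $b\in L^2(\M)$, the function $\ell(z-b)$ is $\mu$-integrable, and for $X\in\M$,
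\begin{equation}\label{ekeland}
 \int\big[\ell(z-b-X)-\ell(z-b)\big]d\mu\le\eps^{-2}\big(2\Re\,\tau((b-a)^*X)+\|X\|_2^2\big)+\delta\|X\|_1.
\end{equation}
Taking $X=\sum t_jX_j$ and averaging, we get
\begin{equation}\label{averaged}
 \int_\Gamma\int_{\T^k}\Big[\ell\Big(z-b-\sum_jt_jX_j\Big)-\ell(z-b)\Big]dt\,d\mu\le\sum_j\big(\eps^{-2}\|X_j\|_2^2+\delta\|X_j\|_1\big).
\end{equation}
The inner integral is nonnegative by Jensen's inequality.

Let $\lambda\in\Gamma$ and $r=\delta\eps^2$, and let $p$ be the spectral projection of $|b-\lambda|$ for $[0,r]$. We claim that $p=0$. Put $y=(b-\lambda)p$, so that $\|y\|\le r$. For $z$ with $|z-\lambda|\le r$ and $\ell(z-b)>-\infty$, consider
$$h(\alpha,\beta)=\int_\T\ell\big(z-b-t(\alpha rp+\beta y)\big)\,dt-\ell(z-b).$$
This function is nonnegative and plurisubharmonic on $\C^2$. At $\alpha=2(z-\lambda)/r$, $\beta=-2$, the operator under the integral is $(z-b)(1-2tp)$, so $h$ has the value $\tau(p)\log2$. The Poisson kernel of the bidisc of radius $4$ at this point is at most $9$. Hence
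$$\int_{\T^2}h(4t_1,4t_2)\,dt\ge\frac{\log2}9\,\tau(p).$$
Now \eqref{regular} and \eqref{averaged}, with $X_1=4rp$ and $X_2=4y$, give
$$\frac{\log2}9\,\gamma r\,\tau(p)\le(32\eps^{-2}r^2+8\delta r)\tau(p)=\frac{\gamma r}{25}\,\tau(p).$$
Thus $p=0$. As $\M$ is finite, the isometry in the polar decomposition of $b-\lambda$ is unitary. So $b-\lambda$ has a bounded inverse of norm at most $1/r$. This proves \eqref{res}, and \eqref{averaged} becomes \eqref{second}.

Finally, $\ell(1-sR(z)X)=-s\,\Re\,\tau(R(z)X)+o(s)$ uniformly on $\Gamma$ as $s\downarrow0$. Replacing $X$ by $sX$ in \eqref{ekeland}, and then multiplying $X$ by unimodular scalars, we obtain
$$\Big|\tau\Big(\Big(2\eps^{-2}(b-a)^*+\int R\,d\mu\Big)X\Big)\Big|\le\delta\|X\|_1,\qquad X\in\M.$$
By duality $b\in\M$ and \eqref{first} holds.
\end{proof}

To estimate operator norms we want to test \eqref{second} on operators of rank one. The next lemma makes this possible. For $\M=\mathbb M_n$ it is just \eqref{second} multiplied by $n$.

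\begin{lemma}\label{transfer}
Let $\pi$ be an irreducible representation of $\M$ on $H$, not necessarily normal, and put $R_\pi=\pi(R)$. For all finite rank operators $X_1,\dots,X_k$ on $H$,
\begin{equation}\label{J}
 \int_\Gamma\int_{\T^k}\log\Big|\det\Big(1-R_\pi(z)\sum_jt_jX_j\Big)\Big|\,dt\,d\mu\le\sum_j\big(\eps^{-2}\|X_j\|_2^2+\delta\|X_j\|_1\big).
\end{equation}
\end{lemma}

\begin{proof}
Choose orthonormal vectors $e_1,\dots,e_n$ whose span contains the ranges of all $X_j$ and $X_j^*$. We regard the $X_j$, and the compression $\widehat R(z)$ of $R_\pi(z)$ to this span, as $n\times n$ matrices. By Kadison's transitivity theorem, $e_i=\pi(c_i)e_1$ for some $c_i\in\M$. Apply Lemma \ref{excision} to the vector state of $e_1$ and the elements $c_i^*c_j$ and $c_i^*R(z)c_j$, $z\in\Gamma$. We get nonzero projections $p_m$ such that the rows $W_m=(c_1p_m,\dots,c_np_m)$ satisfy
$$\|W_m^*W_m-1\otimes p_m\|\to0,\qquad\|W_m^*R(z)W_m-\widehat R(z)\otimes p_m\|\to0.$$
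Replacing $W_m$ by its polar part, we may assume that $W_m^*W_m=1\otimes p_m$. Then the elements $X_j^{(m)}=W_m(X_j\otimes p_m)W_m^*$ of $\M$ satisfy $\|X_j^{(m)}\|_q^q=\tau(p_m)\|X_j\|_q^q$ for $q=1,2$.

Fix $z\in\Gamma$, and define on $\C^k$
$$f_m(t)=\frac1{\tau(p_m)}\,\ell\Big(1-R(z)\sum_jt_jX_j^{(m)}\Big),\qquad f(t)=\log\Big|\det\Big(1-\widehat R(z)\sum_jt_jX_j\Big)\Big|.$$
By Sylvester's identity, $f_m(t)$ is the logarithm of the determinant of $1-W_m^*R(z)W_m(\sum t_jX_j\otimes p_m)$ in $\mathbb M_n(p_m\M p_m)$, for a trace of total mass $n$. So the $f_m$ are locally uniformly bounded above, and $f_m\to f$ wherever $f$ is finite. A sequence of subharmonic functions which is locally uniformly bounded above and converges almost everywhere to a finite limit converges in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho}. Average over $\{\rho\le|t_j|\le1\ \text{for all } j\}$, use the monotonicity of torus means, and let $\rho\uparrow1$. This gives
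$$\liminf_m\int_{\T^k}f_m\,dt\ge\int_{\T^k}f\,dt.$$
All these means are nonnegative, so \eqref{J} follows from \eqref{second} and Fatou's lemma.
\end{proof}

\begin{lemma}\label{weak}
For $\pi$ as above, unit vectors $u,v\in H$ and Borel sets $E\subset\Gamma$,
\begin{equation}\label{W}
 \int_E|\la R_\pi(z)u,v\ra|\,d\mu(z)\le\frac7\eps\,\mu(E)^{1/2}.
\end{equation}
Consequently $\|b-a\|\le4\eps$.
\end{lemma}

\begin{proof}
Put $\varphi=\la R_\pi u,v\ra$. For the single operator $X_1=r\,u\otimes v$, inequality \eqref{J} reads
$$\int\log^+(r|\varphi|)\,d\mu\le\eps^{-2}r^2+\delta r.$$
Taking $r=e/s$ gives $\mu\{|\varphi|>s\}\le(e^2+e)(\eps s)^{-2}\le11(\eps s)^{-2}$ for $s\le(\delta\eps^2)^{-1}$. For larger $s$ the set is empty by \eqref{res}. Integrating $\min(\mu(E),11(\eps s)^{-2})$ over $s>0$ proves \eqref{W}. Irreducible representations determine the norm, so $\|\int R\,d\mu\|\le7/\eps$. The last claim now follows from \eqref{first}.
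\end{proof}

Specialising to the circle, we reach our first aim. No bound on $\|a\|$ is required.

\begin{theorem}\label{angle}
For every $a\in\M$ and $0<\eps\le1$ there is $b\in\M$ with $\|a-b\|\le4\eps$ such that
\begin{itemize}
\item $z-b$ is invertible and $\|(z-b)^{-1}\|\le C\eps^{-2}$ for all $z\in\T$;
\item the Riesz projection $P$ of $b$ for the unit disc satisfies $\|P\|\le7/\eps$.
\end{itemize}
\end{theorem}

\begin{proof}
Haar measure on $\T$ satisfies \eqref{regular} with $\gamma=1/4$, and $P=\int zR(z)\,d\mu(z)$. Apply \eqref{res} and Lemma \ref{weak}.
\end{proof}

\begin{remark}
The order of the bound on $P$ cannot be improved. Let $a=\left(\begin{smallmatrix}0&c/\eps\\0&2\end{smallmatrix}\right)$, with $c$ a small constant and $\eps\ll c$. Every $b$ within $4\eps$ of $a$ has eigenvalues $\lambda_1$ near $0$ and $\lambda_2$ near $2$. Since $b=\lambda_1P+\lambda_2(1-P)$, we get $\|P\|\gtrsim1/\eps$.
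\end{remark}

\section{Approximate diagonalisation}

Now let $\|a\|\le1$, $0<\eps\le1/8$ and $\eta=2^{-N}$ with $N\ge5$. Divide $\Omega=[-2,2]^2\subset\C$ into squares $q$ of side $\eta$, called \emph{cells}, with centres $\lambda_q$. Let $\Gamma$ be the union of their boundaries and $\mu$ normalised arc length on $\Gamma$. Then $d\mu$ is comparable to $\eta\,|dz|$, condition \eqref{regular} holds with $\gamma=\eta/40$, and a square of side $s\ge\eta$ has measure $O(s^2)$.

Take $b$ from the previous section. Then $\|b\|\le3/2$, so the Riesz projections $P_q$ of $b$ for the cells add up to $1$. Our candidate for the approximation is
$$d=\sum_q\lambda_qP_q.$$
To estimate $b-d$ we fix an irreducible representation on $H$, and omit $\pi$ from the notation until the proof of Theorem \ref{main}.

A \emph{scale} is a power $s$ of $2$ with $\eta\le s\le1/32$. Let $\DD_s$ be the family of the $16s^{-2}$ dyadic squares of side $s$ in $\Omega$. We write $cQ$ for the concentric dilate of a square $Q$, and $|\cdot|_\infty$ for the maximum norm of the plane. For $Q\in\DD_s$, let $H_Q$ and $H^*_Q$ be the ranges of $\sum_{q\subset3Q}P_q$ and of its adjoint. Define
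$$|u|_Q=\sup\{|\la u,y\ra|:y\in H_Q^*,\ \|y\|\le1\},\qquad|v|_Q^*=\sup\{|\la x,v\ra|:x\in H_Q,\ \|x\|\le1\},$$
$$w_Q(u,v)=|u|_Q\,|v|_Q^*,\qquad S_s(u,v)=s\sum_{Q\in\DD_s}w_Q(u,v).$$
For a function $f$ on the plane, $f(d)$ means $\sum_qf(\lambda_q)P_q$.

\begin{lemma}\label{calculus}
Let $s$ be a scale and $u,v\in H$.
\begin{itemize}
\item[(i)] If $Q\in\DD_s$ and $f$ is supported in $3Q$ with Lipschitz constant $O(1/s)$, then $\|f(d)u\|\lesssim\eps^{-1}|u|_Q$ and $\|f(d)^*v\|\lesssim\eps^{-1}|v|^*_Q$.
\item[(ii)] $|\la(b-d)u,v\ra|\lesssim\eps^{-1}S_s(u,v)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write $f(d)=\frac1{2\pi i}\sum_qf(\lambda_q)\oint_{\partial q}R\,dz$. The edges on $\partial\Omega$ contribute $O(1)$, since $\|R\|\le2$ there. Every other edge occurs twice, with opposite orientations. Its total coefficient is $O(\eta/s)$, and vanishes outside $3Q$. By \eqref{W}, $\|f(d)\|\lesssim1+(s\eps)^{-1}\mu(3Q)^{1/2}\lesssim\eps^{-1}$. It remains to note that $f(d)$ has range in $H_Q$ and $f(d)^*$ has range in $H_Q^*$.

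(ii) We have $b-d=\sum_{Q\in\DD_s}D_Q$, where
$$D_Q=\sum_{q\subset Q}(b-\lambda_q)P_q=\frac1{2\pi i}\sum_{q\subset Q}\oint_{\partial q}(z-\lambda_q)R(z)\,dz.$$
As $|z-\lambda_q|\le\eta$ on $\partial q$, \eqref{W} gives $\|D_Q\|\lesssim s/\eps$. The ranges of $D_Q$ and $D_Q^*$ lie in $H_Q$ and $H_Q^*$, so $|\la D_Qu,v\ra|\lesssim\eps^{-1}s\,w_Q(u,v)$.
\end{proof}

It therefore suffices to find, for each pair of unit vectors, one scale at which $S_s$ is small. We start with an almost orthogonality estimate which is uniform over all scales. Here \eqref{J} is needed for operators of large rank.

\begin{lemma}\label{bessel}
There is $K=\exp(C\eps^{-2})\ge\eps^{-2}$ with the following property. Let $s$ be a scale, and for $Q\in\DD_s$ let $x_Q\in H_Q$ and $y_Q\in H_Q^*$ have norm at most $1$. Then for every finite rank $X$ and $\alpha>0$,
\begin{equation}\label{B1}
 \#\{Q\in\DD_s:|\la Xx_Q,y_Q\ra|>\alpha\}\le K^2\alpha^{-2}\|X\|_2^2.
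\end{equation}
Consequently, for every family $\FF\subset\DD_s$ of $m$ squares,
\begin{equation}\label{B2}
 \sum_{Q\in\FF}|\la Xx_Q,y_Q\ra|\le2K\sqrt m\,\|X\|_2,\qquad\Big\|\sum_{Q\in\FF}x_Q\otimes y_Q\Big\|_2\le2K\sqrt m.
\end{equation}
\end{lemma}

\begin{proof}
Let $\FF$ be the family counted in \eqref{B1}, and suppose that it has $m\ge1$ members. Multiply $X$ on the right by the orthogonal projection onto the span of $\{x_Q:Q\in\FF\}$. This allows us to assume that $X$ has rank at most $m$. Put
$$X'=s\sqrt m\,X/\|X\|_2,\qquad Y_Q=s\,x_Q\otimes y_Q\quad(Q\in\FF).$$
Then $\|X'\|_2^2=ms^2$ and $\|X'\|_1\le ms$. Let $I(z)\ge0$ be the inner integral in \eqref{J} for these $m+1$ operators. Since $\delta\le s$,
\begin{equation}\label{I}
 \int I\,d\mu\le4\eps^{-2}ms^2.
\end{equation}

Fix $Q\in\FF$, with centre $c$. Setting all variables but those of $X'$ and $Y_Q$ equal to zero can only decrease the torus mean. So Lemma \ref{mahler} gives
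$$s\,|\la R(z)X'R(z)x_Q,y_Q\ra|\le2e^{2I(z)},\qquad z\in\Gamma.$$
Because $x_Q\in H_Q$ and $y_Q\in H_Q^*$, the function
$$g(z)=\frac{(z-c)^2}{200s}\,\la R(z)X'R(z)x_Q,y_Q\ra$$
extends analytically to the exterior of $3Q$, including infinity. It satisfies
$$|g(\infty)|\ge\frac{\alpha\sqrt m}{200\|X\|_2},\qquad\log^+|g|\le2I\quad\text{on }\Gamma\cap(14Q\setminus3Q).$$
Also $14Q\subset\Omega$, because $3Q$ meets the spectrum of $b$ and $s\le1/32$.

By the maximum principle there is $\zeta\in\partial(9Q)$ with $|g(\zeta)|\ge|g(\infty)|$. Consider the squares centred at a vertex of the grid nearest to $\zeta$, with half-sides $s,s+\eta,\dots,2s$. They lie in $14Q\setminus3Q$, and their boundaries are disjoint subsets of $\Gamma$. Each contains $\zeta$ at distance at least $s/2$ from its boundary. By comparison with half-planes, its harmonic measure at $\zeta$ has density $O(1/s)$. Apply the subharmonicity of $\log^+|g|$ in each of these $1+s/\eta$ squares and add. We obtain
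$$s^2\log^+|g(\infty)|\lesssim\int_{14Q}I\,d\mu.$$
The squares $14Q$ have bounded overlap. Summing over $\FF$ and using \eqref{I} gives
$$\log^+\frac{\alpha\sqrt m}{200\|X\|_2}\lesssim\eps^{-2},$$
which is \eqref{B1}.

By \eqref{B1}, the $j$-th largest of the numbers $|\la Xx_Q,y_Q\ra|$ is at most $K\|X\|_2/\sqrt j$. This gives the first inequality in \eqref{B2}. The second follows by duality, since $\Tr(X(x\otimes y))=\la Xx,y\ra$.
\end{proof}

For unit vectors $u,v$, the choice $X=u\otimes v$ gives
\begin{equation}\label{B3}
 \#\{Q\in\DD_s:w_Q(u,v)>\alpha\}\le K^2\alpha^{-2},\qquad\sum_{Q\in\FF}w_Q(u,v)\le2K\sqrt{\#\FF}.
\end{equation}
In particular $S_s(u,v)\le8K$. The step from boundedness to smallness rests on the following well known property of Hilbert space; compare \cite{Ja}.

\begin{lemma}\label{james}
Let $Z_1,\dots,Z_{2^k}$ be vectors of norm at most $c_1$ in an inner product space, and $\Lambda_1,\dots,\Lambda_{2^k}$ linear functionals of norm at most $c_2$. Suppose that $\Re\,\Lambda_j(Z_i)\ge c_3>0$ for $i<j$, and $\Lambda_j(Z_i)=0$ for $i\ge j$. Then $k\le(2c_1c_2/c_3)^2$.
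\end{lemma}

\begin{proof}
Split a dyadic block of indices into its two halves, and let $j$ be the first index of the second half. Applying $\Lambda_j$ shows that the means of $Z_i$ over the two halves are at distance at least $c_3/c_2$. So each of the $k$ dyadic martingale differences of $i\mapsto Z_i$ has norm at least $c_3/(2c_2)$ at every point. These differences are orthogonal, whence $k(c_3/2c_2)^2\le c_1^2$.
\end{proof}

\begin{proposition}\label{small}
Let $0<\theta\le1$ and $N\ge\exp((K/\theta)^C)$, with $C$ sufficiently large. Then for all unit vectors $u,v\in H$ there is a scale $s$ with $S_s(u,v)<\theta$.
\end{proposition}

\begin{proof}
Suppose that $S_s(u,v)\ge\theta$ at every scale. Write $w_Q=w_Q(u,v)$, $Z=u\otimes v$ and $\beta=\theta/K$. Fix a power $L$ of $2$ with $256/\beta\le L<512/\beta$. Think of $Z$ as the block matrix $(P_qZP_{q'})$. We construct functionals which detect $Z$ at distance about $s$ from the diagonal, and bounded truncations of $Z$ to neighbourhoods of the diagonal.

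\smallskip
\emph{The functionals.} Let $s$ and $Ls$ be scales. Call $Q\in\DD_s$ \emph{heavy} if $w_Q\ge\theta s/32$. The other squares contribute at most $\theta/2$ to $S_s$. By \eqref{B3} there are therefore at least $\beta^2/(16s^2)$ heavy squares. Call $U\in\DD_{Ls}$ \emph{rich} if it contains more than $121$ heavy squares. The remaining members of $\DD_{Ls}$ contain in all at most $121\cdot16/(Ls)^2\le\beta^2/(32s^2)$ heavy squares. So the number $n_s$ of rich squares satisfies
$$n_s\ge\frac{\beta^2}{32s^2L^2}\gtrsim\frac{\beta^4}{s^2}.$$

Each rich $U$ contains heavy squares $Q_1,Q_2$ whose centres are at $|\cdot|_\infty$-distance at least $6s$. Now
$$\big(|u|_{Q_1}|v|^*_{Q_2}\big)\big(|u|_{Q_2}|v|^*_{Q_1}\big)=w_{Q_1}w_{Q_2}.$$
After interchanging $Q_1$ and $Q_2$ if necessary, we can thus choose unit vectors $y_U\in H^*_{Q_1}\subset H_U^*$ and $x_U\in H_{Q_2}\subset H_U$ with
$$\la Zx_U,y_U\ra=\la x_U,v\ra\la u,y_U\ra\ge\theta s/32.$$
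On the finite rank operators, with the norm $\|\cdot\|_2$, define
$$\Lambda_s(X)=\frac1{sn_s}\sum_{U\text{ rich}}\la Xx_U,y_U\ra.$$
By construction and by \eqref{B2} at scale $Ls$,
\begin{equation}\label{Lambda}
 \Lambda_s(Z)\ge\theta/32,\qquad\|\Lambda_s\|\le\frac{2K}{s\sqrt{n_s}}\lesssim K\beta^{-2}.
\end{equation}

\smallskip
\emph{The truncations.} Let $B\ge2$ be a parameter and $r$ a scale. Call $Q\in\DD_r$ \emph{good} if $w_Q\le Br$, and \emph{bad} otherwise. Choose functions $\chi_Q,\psi_Q$ with Lipschitz constants $O(1/r)$ as follows: $\chi_Q$ is supported in $2Q$ and $\sum_Q\chi_Q=1$ on $\Omega$, while $\psi_Q$ is supported in $3Q$ and equals $1$ on $\frac52Q$. Put
$$Z_r=\sum_{Q\text{ good}}\chi_Q(d)\,Z\,\psi_Q(d).$$
By Lemma \ref{calculus}(i), the term indexed by $Q$ is $x\otimes y$ with $x\in H_Q$, $y\in H_Q^*$ and $\|x\|\|y\|\lesssim\eps^{-2}w_Q$. By \eqref{B2}, the terms with $w_Q\le r$ have a sum of norm $O(\eps^{-2}K)$. By \eqref{B3} there are at most $K^2(2^jr)^{-2}$ terms with $2^jr<w_Q\le2^{j+1}r$, so their sum has norm $O(\eps^{-2}K^2)$. Hence
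\begin{equation}\label{Z}
 \|Z_r\|_2\lesssim K^3\log B.
\end{equation}
We can also write
$$Z_r=\sum_{q,q'}k_r(\lambda_q,\lambda_{q'})P_qZP_{q'},\qquad k_r(z,z')=\sum_{Q\text{ good}}\chi_Q(z)\psi_Q(z').$$
Here $k_r(z,z')=0$ if $|z-z'|_\infty>5r/2$. Also $k_r(z,z')=1$ if $|z-z'|_\infty\le r/4$ and $z\in\Omega$ lies in no $2Q$ with $Q$ bad.

\smallskip
\emph{The pairing.} Only cells $q\subset3Q_1$ and $q'\subset3Q_2$ contribute to $\la Z_rx_U,y_U\ra$. These two squares are at $|\cdot|_\infty$-distance at least $3s$. Therefore
\begin{equation}\label{zero}
 \Lambda_s(Z_r)=0,\qquad r\le s.
\end{equation}
Suppose instead that $r\ge16Ls$, so that $3U$ has side less than $r/4$. Then $\la Z_rx_U,y_U\ra=\la Zx_U,y_U\ra$ unless $3U$ meets $2Q$ for some bad $Q\in\DD_r$. In that case $U\subset3Q$. By \eqref{B3}, the squares $3Q$ with $Q$ bad have total area at most $9K^2/B^2$. So there are at most $K^2/(Bs)^2$ exceptional squares $U$. Applying \eqref{B2} to them, and then \eqref{Z}, gives
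$$|\Lambda_s(Z_r-Z)|\le\frac{2K}{sn_s}\cdot\frac K{Bs}\,\|Z_r-Z\|_2\lesssim\frac{K^5\log B}{\beta^4B}.$$
Take for $B$ a sufficiently large absolute power of $K/\theta$. The left side is then at most $\theta/64$, and \eqref{Lambda} yields
\begin{equation}\label{positive}
 \Re\,\Lambda_s(Z_r)\ge\theta/64,\qquad r\ge16Ls.
\end{equation}

Let $s_j=(16L)^{-j}/32$ for $j=1,\dots,J$, where $J$ is maximal with $s_J\ge\eta$. By \eqref{Lambda}--\eqref{positive}, Lemma \ref{james} applies to $Z_{s_j}$ and $\Lambda_{s_j}$, $j\le2^k$, whenever $2^k\le J$. So $\log J$ is at most an absolute power of $K/\theta$. Since $N\lesssim(J+1)\log L$, this contradicts the assumption on $N$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For every $0<\eps<1$ there is $\kappa(\eps)<\infty$ with the following property. Let $\M$ be any finite von Neumann algebra and $a\in\M$ a contraction. Then there are an invertible $v\in\M$ and a normal $y\in\M$, with at most $\kappa(\eps)$ points in its spectrum, such that
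$$\|a-vyv^{-1}\|\le\eps\qquad\text{and}\qquad\|v\|\,\|v^{-1}\|\le\kappa(\eps).$$
One may take $\kappa(\eps)=\exp\exp\exp(C\eps^{-2})$.
\end{theorem}

\begin{proof}
It is enough to achieve an error $O(\eps)$ for $\eps\le1/8$. Assume first that $\M$ has a faithful normal tracial state. Take $\theta=\eps^2$ and the least $N$ allowed by Proposition \ref{small}. This choice can be made before constructing $b$, because $K$ does not depend on $N$. By that proposition and Lemma \ref{calculus}(ii), $\|\pi(b-d)\|\lesssim\eps$ for every irreducible $\pi$. With Lemma \ref{weak} this gives $\|a-d\|\lesssim\eps$.

There are $n=16\cdot4^N$ cells, and $\|P_q\|\lesssim\eps^{-1}$ by \eqref{W}. Put $h=\sum_qP_q^*P_q$. Since $\sum_qP_q=1$, we have $1/n\le h\le Cn\eps^{-2}$. Moreover $hP_q=P_q^*P_q=P_q^*h$. So the idempotents $h^{1/2}P_qh^{-1/2}$ are mutually orthogonal projections, and $y=h^{1/2}dh^{-1/2}$ is normal with spectrum in $\{\lambda_q\}$. For $v=h^{-1/2}$ we have $d=vyv^{-1}$ and $\|v\|\|v^{-1}\|\lesssim n/\eps$.

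An arbitrary finite von Neumann algebra is a direct sum of algebras with faithful normal tracial states. The points $\lambda_q$ and the bounds on $h$ are the same in every summand, so the general case follows.
\end{proof}

For matrices, \eqref{W} alone gives a weaker conclusion with the best possible dependence on $\eps$.

\begin{proposition}\label{LRG}
For every contraction $a\in\mathbb M_n$ and $0<\eps\le1/8$ there is $b\in\mathbb M_n$ with $\|a-b\|\le4\eps$ and
$$\|(z-b)^{-1}\|\le\frac C{\eps\,\dist(z,\sigma(b))},\qquad z\notin\sigma(b).$$
In particular $b$ is diagonalisable, and the spectral projection of each eigenvalue has norm at most $C/\eps$.
\end{proposition}

\begin{proof}
Let $b$ be a limit point, as $N\to\infty$, of the matrices constructed above. The measures $\mu$ converge weakly to normalised area on $\Omega$. Let $u,v$ be unit vectors and $E\subset\Omega\setminus\sigma(b)$ a closed disc of radius $\rho$. By \eqref{W}, the area integral of $|\la(z-b)^{-1}u,v\ra|$ over $E$ is $O(\rho/\eps)$. If $|z|\le7/4$, apply the mean value property on the disc about $z$ of radius $\dist(z,\sigma(b))/16$. If $|z|>7/4$, use $\|b\|\le3/2$ and the Neumann series.
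\end{proof}

\begin{remark}
The factor $1/\eps$ is needed here, and hence $\kappa(\eps)\gtrsim1/\eps$. Write the nilpotent Jordan block as $a=U-u\otimes v$, with $U$ the cyclic shift and $u,v$ unit vectors. Let $\eps$ be small, $(3/4)^n\le\eps$, and $b=a+x$ with $\|x\|\le\eps$. For $|z|\le3/4$ put $R_0=(z-U-x)^{-1}$ and $g=1+\la R_0u,v\ra$. Then
$$(z-b)^{-1}=R_0-g^{-1}\,(R_0u)\otimes(R_0^*v),\qquad g(z)=\frac{z^n}{z^n-1}+O(\eps)=O(\eps).$$
So $g'=O(\eps)$ on $|z|\le1/2$. If $g$ has a zero in this disc, then $\dist(z,\sigma(b))\|(z-b)^{-1}\|\gtrsim1/\eps$ near that zero. Otherwise the same inequality holds at $z=0$.
\end{remark}

\section{Triangular forms and inner functions}

Theorem \ref{main} has consequences for the two standard kinds of subdiagonal algebra. We begin with nest algebras. A finite chain of projections $0=e_0\le e_1\le\dots\le e_k=1$ in $\M$ determines the subdiagonal algebra $\A=\{x:xe_j=e_jxe_j\text{ for all }j\}$. Its expectation is $\Phi(x)=\sum_j(e_j-e_{j-1})x(e_j-e_{j-1})$.

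\begin{corollary}
Let $\M$ be a finite von Neumann algebra. Every $a\in\M$ is a norm limit of elements $d$, each lying in such an algebra $\A$, with $\Phi(d)$ a linear combination of the projections $e_j-e_{j-1}$. The distance from $a$ to the nilpotent elements of $\M$ is at most the spectral radius of $a$. In particular every quasinilpotent element is a norm limit of nilpotents.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, $a$ is a limit of elements $d=\sum_{j=1}^k\lambda_jP_j$, where the $P_j$ are nonzero, mutually annihilating idempotents with sum $1$. Let $e_j$ be the range projection of $P_1+\dots+P_j$. Then $d\in\A$ and $\Phi(d)=\sum\lambda_j(e_j-e_{j-1})$. So $d-\Phi(d)$ is nilpotent, and $\|\Phi(d)\|$ is the spectral radius of $d$. The upper semicontinuity of the spectral radius completes the proof.
\end{proof}

We turn to $H^\infty(\T)\bar\otimes\M$. By a \emph{continuous inner function} we mean a norm continuous $\M$-valued function on the closed disc, analytic inside and unitary on $\T$. The basic examples are the finite Blaschke-Potapov products
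$$\prod_{j=1}^k\big(b_{\lambda_j}(z)p_j+1-p_j\big)\,u,\qquad b_\lambda(z)=\frac{z-\lambda}{1-\bar\lambda z},$$
with $|\lambda_j|<1$, projections $p_j\in\M$ and a unitary $u\in\M$. For matrices there are no others. In a ${\rm II}_1$ factor, a continuous inner function can fail to be invertible on a whole open set.

\begin{theorem}\label{inner}
Let $\M$ be a finite von Neumann algebra. Every $\M$-valued continuous inner function $\Theta$ is a uniform limit of finite Blaschke-Potapov products.
\end{theorem}

\begin{proof}
Let $\M$ act on $H$. On $H^2(H)$ let $S$ be the shift and $T_f$ the Toeplitz operator with symbol $f$. The projection onto $\mathcal K=H^2(H)\ominus\Theta H^2(H)$ is $e=1-T_\Theta T_{\Theta^*}$. For trigonometric polynomials $f,g$, the matrix of $T_{fg}-T_fT_g$ over $\M$ has finitely many nonzero entries. Hence $e$ is a norm limit of such matrices. It follows that $e$ is a finite projection of $\M\bar\otimes B(H^2)$ and that $\|S^{*k}e\|\to0$.

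We use the standard unitary realisation of $\Theta$. Since $\mathcal K\oplus\Theta H=H\oplus S\mathcal K$, the formula
$$U(f\oplus\xi)=S^*(f+\Theta\xi)\oplus(f+\Theta\xi)(0)$$
defines a unitary $U=(U_{ij})_{i,j=1}^2$ on $\mathcal K\oplus H$. It belongs to the finite von Neumann algebra $\mathsf N=(e\oplus1)\big(\M\bar\otimes B(H^2\oplus\C)\big)(e\oplus1)$. The spectral radius of $U_{11}=S^*e$ is less than $1$. Comparing Taylor coefficients gives
\begin{equation}\label{realisation}
 \Theta(z)=U_{22}+zU_{21}(1-zU_{11})^{-1}U_{12}.
\end{equation}

By Theorem \ref{main} in $e\mathsf Ne$, we can approximate $U_{11}$ by $d=\sum_{j=1}^k\bar\lambda_jP_j$, with distinct $\lambda_j$ and spectral idempotents $P_j$. Adding a small scalar, we may assume that $0<|\lambda_j|<1$. Put $g=\sum_{m\ge0}d^{*m}U_{21}^*U_{21}d^m$. This series converges uniformly for $d$ near $U_{11}$, and $U_{11}^*U_{11}+U_{21}^*U_{21}=e$. So $g\to e$ as $d\to U_{11}$. The identity $d^*gd+U_{21}^*U_{21}=g$ shows that
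$$V'=\begin{pmatrix}g^{1/2}dg^{-1/2}\\U_{21}g^{-1/2}\end{pmatrix}$$
is an isometry on $\mathcal K$. It is close to the first column $V$ of $U$, so $V'=WV$ for a unitary $W\in\mathsf N$ close to $1$. Define $\Psi$ by \eqref{realisation} with $WU$ in place of $U$. As $WU$ is unitary, $\Psi$ is a continuous inner function. It tends uniformly to $\Theta$ as $d\to U_{11}$, and it has the form
\begin{equation}\label{fractions}
 \Psi(z)=c_0+\sum_{j=1}^k\frac{c_j}{1-\bar\lambda_jz},\qquad c_j\in\M.
\end{equation}

It remains to factor an inner function of this form. Let $p$ be the range projection of $c_k$. Taking the residue at $\lambda_k$ in the identity $\Psi(1/\bar z)^*\Psi(z)=1$ gives $c_k^*\Psi(\lambda_k)=0$, that is, $p\Psi(\lambda_k)=0$. Therefore $(b_{\lambda_k}^{-1}p+1-p)\Psi$ has no pole at $\lambda_k$. It has none at $1/\bar\lambda_k$ either, since $b_{\lambda_k}^{-1}$ vanishes there and $(1-p)c_k=0$. So it is an inner function of the form \eqref{fractions} with $k-1$ in place of $k$. After $k$ steps we reach a constant unitary.
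\end{proof}

\begin{remark}
Each of Theorems \ref{main} and \ref{inner} characterises finiteness. If $\M$ is not finite, it contains a nonunitary isometry $w$. Put $a=w/2$. For $|z|\le1/4$ the operator $z-a$ is left invertible but not invertible, and this persists under small perturbations. So $a$ is not a limit of elements with finite spectrum. For the same reason the continuous inner function $(1-aa^*)^{-1/2}(z-a)(1-za^*)^{-1}(1-a^*a)^{1/2}$ is not a uniform limit of finite Blaschke-Potapov products.
\end{remark}

\end{document}
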